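\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\Nb}{\mathcal N}
\newcommand{\Ha}{\mathcal H^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Div}{div}

\title{Almost classical solutions and pinch-off for the planar Mullins--Sekerka evolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every set of finite perimeter in the two-dimensional torus is the initial value of a global weak solution of the Mullins--Sekerka evolution that is smooth and embedded outside a closed set of times of arbitrarily small measure. No smallness and no convergence of energies is assumed. The solution satisfies the pointwise Gibbs--Thomson law and the sharp dissipation inequality.

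We also show that such a solution has to be selected. For an open set of smooth, nearly flat strips, the classical solution breaks down in finite time, one weak solution develops a hidden boundary and relaxes to flat strips, and uncountably many others break into droplets. For a symmetric strip the breakdown is a pinch-off with bounded dissipation. The main tool is a variational time discretization with a topological constraint.
\end{abstract}

\section{Introduction}

The Mullins--Sekerka evolution (MS) shortens the boundary between two phases while conserving their volumes. It is nonlocal and of third order, and it has no comparison principle. Smooth solutions exist for a short time and weak solutions exist for all time, but for large data little connects these two facts.

The gap is visible in the relaxation theorem of Otto, Schubert, and Westdickenberg \cite{OSW}. That theorem concerns solutions satisfying a structural hypothesis, for which its authors offer the picture of a strong solution with finitely many singular times. No solution of this kind is known to exist for general data. To our knowledge it has been open, even in the plane, whether a general initial set admits a weak solution that is smooth at most times. We show that it does. We also show that arbitrary weak solutions cannot be expected to behave in this way.

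We work on $\T=\R^2/\mathbb Z^2$. A \emph{classical solution} is a smoothly evolving open set $\Omega(t)$ with embedded boundary $\Gamma$, outer normal $\nu$, curvature $H$ (positive for a disc), and outward velocity $V$, such that
\begin{equation}\label{eq:MS}
\Delta f=0\ \text{ in }\T\setminus\Gamma,\qquad f=H\ \text{ on }\Gamma,\qquad V=\partial_\nu f^{\rm out}-\partial_\nu f^{\rm in}.
\end{equation}
With $\chi=\mathbf 1_\Omega$, the first and third equations say $\partial_t\chi=\Delta f$. The perimeter $P(\Omega)$ decreases at the rate
\[
D:=\int_\T|\nabla f|^2 .
\]

In a weak solution, parts of the interface may touch. A \emph{curve system} $\gamma$ is a finite family of closed curves of class $H^2$, parametrized by arclength, that can be approximated uniformly by families of disjoint simple closed curves. Thus the curves may touch but not cross. We write $L(\gamma)$ for the total length, $\theta$ for the number of branches through a point, and $\nu$ for the clockwise rotation of $\gamma'$. The curvature is defined by $\gamma''=-H\nu$. We say that $\gamma$ \emph{bounds} $\Omega$ if
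\begin{equation}\label{eq:bounds}
\int_\Omega\Div\xi=\int_\gamma\xi\cdot\nu\,ds\qquad\text{for all }\xi\in C^1(\T;\R^2).
\end{equation}
In this case the reduced boundary $\partial^*\Omega$ is, up to a null set, the set where $\theta$ is odd. The difference $L(\gamma)-P(\Omega)\ge0$ is the length of the \emph{hidden boundary}.

\begin{definition}\label{def:weak}
A \emph{state} is a triple $(\Omega,\gamma,f)$, where the curve system $\gamma$ bounds $\Omega$, $f\in H^1(\T)$, and
\begin{equation}\label{eq:GT}
H=f\quad\text{a.e.\ where $\theta$ is odd},\qquad H=0\quad\text{a.e.\ where }\theta\ge2 .
\end{equation}
A \emph{weak solution} on $[0,T)$ starting from $\Omega_0$ consists of an $L^1$-continuous family $\Omega(t)$ with $\Omega(0)=\Omega_0$, a potential $f\in L^2_{\rm loc}([0,T);H^1(\T))$, and an energy $\E:[0,T)\to[0,\infty)$ with $\E(0)=P(\Omega_0)$, such that:
\begin{enumerate}
\item[(1)] $\partial_t\chi=\Delta f$ in the sense of distributions;
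\item[(2)] for almost every $t$ there is a curve system $\gamma(t)$ of length $\E(t)$ for which $(\Omega(t),\gamma(t),f(t))$ is a state;
\item[(3)] $\E(t_2)+\int_{t_1}^{t_2}D\,dt\le\E(t_1)$ for all $0\le t_1<t_2<T$.
\end{enumerate}
A time $t>0$ is \emph{regular} if, on a neighborhood of $t$, the sets form a classical solution and $\E=P(\Omega)$. The remaining times form the relatively closed \emph{singular set} $\Sigma\subset(0,T)$.
\end{definition}

Every state satisfies the varifold form of the Gibbs--Thomson law,
\begin{equation}\label{eq:var}
\int_\gamma\gamma'\cdot\nabla\xi\,\gamma'\,ds=\int_\Omega\Div(f\xi)\qquad\text{for all }\xi\in C^1(\T;\R^2).
\end{equation}
Definition~\ref{def:weak} therefore contains the periodic version of R\"oger's notion of solution \cite{Roe}. It also contains the sharp dissipation inequality of Hensel and Stinson \cite{HS}, with a single potential and between any two times. By lower semicontinuity, $P(\Omega(t))\le\E(t)$ for every $t$.

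Our main result is the following.

\begin{theorem}[Almost classical solutions]\label{thm:main}
Let $\Omega_0\subset\T$ have finite perimeter and $0<|\Omega_0|<1$, and let $\eps>0$. There is a weak solution on $[0,\infty)$ starting from $\Omega_0$ whose singular set satisfies
\[
|\Sigma|\le\eps .
\]
More precisely, $D\ge P(\Omega_0)/\eps$ almost everywhere on $\Sigma$. In addition, $\E(t)\le P(\Omega(t))+\eps$ for all $t$.
\end{theorem}

The second result concerns the first singularity of a smooth solution and what can follow it. Points of $\T$ are written $(x,z)$, and we set
\[
u_0(x):=\tfrac1{20}+(1-\cos2\pi x)^2 .
\]

\begin{theorem}[Pinch-off and loss of uniqueness]\label{thm:strip}
The following holds for all sufficiently small $\lambda>0$. Let $\Omega_0=\{h_-(x)<z<h_+(x)\}$, where $h_\pm$ are smooth and periodic with $\norm{h_\pm\mp\lambda u_0}_{C^1}<\lambda^2$.
\begin{enumerate}
\item[(i)] The classical solution has a maximal time of existence $T_*<1$. If $h_\pm=\pm\lambda u_0$, then $D\ls\lambda^2$ on $(0,T_*)$, and the boundary converges in $C^1$, as $t\uparrow T_*$, to two graphs that touch.
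\item[(ii)] There is a global weak solution that has a hidden boundary for a set of times of positive measure, and whose $L^1$ distance to the flat horizontal strips of area $|\Omega_0|$ tends to zero as $t\to\infty$.
\item[(iii)] There are uncountably many global weak solutions with $\E(1)<2$. For $t\ge1$ all their boundary curves are contractible, and they stay at a positive distance from these strips.
\end{enumerate}
\end{theorem}

\begin{remark}[Finitely many exceptional intervals]
The set $(\Sigma\cup\{0\})\cap[0,T]$ is compact. On every bounded time interval, the solution of Theorem~\ref{thm:main} is therefore classical outside finitely many intervals of total length at most $2\eps$. This is the picture proposed in \cite{OSW}, with short intervals in place of single times.
\end{remark}

\begin{remark}[What is not proved]
The solution in Theorem~\ref{thm:main} depends on $\eps$, and we do not reach $\eps=0$. The unconditional existence of BV solutions in the sense of \cite{LS} thus remains open, as does the analogue of Theorem~\ref{thm:main} in three dimensions or on the whole plane. We do not claim that our solutions are limits of the Cahn--Hilliard equation or of the scheme in \cite{LS}.
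\end{remark}

\begin{remark}[Higher dimensions]
Taking products with a flat torus turns Theorem~\ref{thm:strip} into examples of pinch-off, and of nonuniqueness of varifold solutions with smooth data, in every dimension.
\end{remark}

\subsection{Review of literature}

\paragraph{Existence.}
Short-time existence goes back to Chen \cite{Che93} in the plane, and to Chen, Hong, and Yi \cite{CHY} and Escher and Simonett \cite{ES} in general. Planar graphs of nearly critical regularity are treated in \cite{EMM}. Luckhaus and Sturzenhecker \cite{LS} constructed global BV solutions under the assumption that their scheme produces no hidden boundary. Without such an assumption there are the varifold solutions of Chen \cite{Che96}, of R\"oger \cite{Roe} (based on Sch\"atzle \cite{Sch}), and of Hensel and Stinson \cite{HS}. None of these constructions yields smoothness at any time.

\paragraph{Regularity and uniqueness.}
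Fischer, Hensel, Laux, and Simon \cite{FHLS} proved that a weak solution agrees with the classical one as long as the latter exists. Theorem~\ref{thm:strip} shows that uniqueness can end there for an open set of data, so that its failure is not tied to symmetry. The large-data results we know concern late times. These are the eventual graph structure in $\R^3$ of \cite{OSW}, and the convergence of planar flat flows in \cite{JMPS,ADK}. Theorem~\ref{thm:main} also covers the coarsening stage that comes before.

\paragraph{Singularities.}
For the Muskat problem without surface tension, contact of two sheets of bounded curvature is excluded \cite{GS}. For curve diffusion, which is local, Giga and Ito \cite{GI} showed that embedded curves can pinch. We are not aware of an earlier proof of pinch-off for the two-phase MS evolution.

\subsection{Discussion of optimality}\label{ss:opt}

By Theorem~\ref{thm:strip}(ii), the singular set of a weak solution can have positive measure. So there is no analogue, valid for all weak solutions, of Leray's structure theorem for the Navier--Stokes equations \cite{Ler}. Some selection, as in Theorem~\ref{thm:main}, is necessary.

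The reason can be seen in the linearization. For a thin strip $\{|z|<\lambda u\}$ the potential equals $-\lambda u_{xx}$ on $\{z=0\}$, to leading order, and is harmonic elsewhere. For wave numbers $k\in2\pi\mathbb Z$ this gives
\begin{equation}\label{eq:lin}
\partial_t\hat u+\mu(k)\hat u=0,\qquad\mu(k)=|k|^3\tanh(|k|/2).
\end{equation}
This equation does not preserve positivity. We have $u_0=\frac{31}{20}-2\cos2\pi x+\frac12\cos4\pi x$ and $\mu(4\pi)\ge8\mu(2\pi)$. At the time $t_0=1/(10\mu(2\pi))<1$, the solution starting from $u_0$ therefore satisfies
\begin{equation}\label{eq:neg}
u(0,t_0)\le\tfrac{31}{20}-2e^{-0.1}+\tfrac12e^{-0.8}<-0.03 .
\end{equation}
The two boundaries must meet. Afterwards the strip may either break or persist as a film of zero thickness.

\subsection{Method}

\subsubsection{Regularity by selection}

Leray's argument uses that the dissipation is finite at almost every time and that finite dissipation starts a smooth solution. For planar MS, a bound on $D$ controls the curves in $H^2$. It does not keep them apart, however, and any number of sheets may touch along a complicated set.

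We do not analyze the motion of such configurations. We show that one can always leave them at an infinite rate of dissipation. This yields an alternative: every set of finite perimeter starts a weak solution that is either classical for a short time or has $D(t)\to\infty$ as $t\downarrow0$. Since the total dissipation is bounded, a solution assembled from such pieces spends little time in the second case.

\subsubsection{Keeping a hole open}

At a point of contact, cutting a hole in the film between two sheets gains length and moves very little mass. The difficulty is to exclude that the hole closes again as its initial size tends to zero. For mean curvature flow, the related instability of singular minimal surfaces is proved in \cite{ST,Mot}, where a local energy inequality is available. We have no such inequality for MS.

Instead we impose a constraint in the time discretization: the phase must contain a path through the hole. In the plane, this constraint can act only by producing a film of zero thickness, which Definition~\ref{def:weak} allows. The limit is therefore an exact weak solution. If its dissipation stayed bounded along a sequence of times tending to zero, the curves would converge in $C^1$ to the uncut configuration and would block the path.

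Double lines created by a connectedness constraint appear in the static problem of \cite{DMNP}. Our regularity argument for a single time step uses the replacement of arcs by chords, as in \cite{HaSc}.

\subsection{Notation and organization}

We write $A\ls B$ if $A\le CB$; the dependence of $C$ is specified where it matters. The mean of $u$ over $\T$ is $\bar u$. Sets converge in $L^1$. Convergence of closed curves refers to constant-speed parametrizations over $\R/\mathbb Z$. We often use that sets of bounded perimeter form a compact subset of $L^1$, so that for such sets closeness in $H^{-1}$ implies closeness in $L^1$, uniformly.

\paragraph{Organization.}
Section~\ref{S:main} states four propositions and deduces the theorems from them. The propositions are proved in Sections~\ref{S:flow}--\ref{S:strip}. The appendix contains the compactness of states.

\section{Central propositions and proof of the main theorems}\label{S:main}

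We begin with the compactness statement, which is proved in the appendix.

\begin{lemma}\label{l:comp}
Consider states with $L(\gamma)\le L_0$ and $m_0\le|\Omega|\le1-m_0$, where $m_0>0$. They satisfy
\[
\norm f_{H^1}\le C(L_0,m_0)\,(1+\norm{\nabla f}_2).
\]
Every sequence of such states with $\norm{\nabla f_j}_2$ bounded has a subsequence that converges to a state, with $\Omega_j\to\Omega$, $\gamma_j\to\gamma$ in $C^1$, and $f_j\rightharpoonup f$ in $H^1$.
\end{lemma}

Next we describe the constraints that we can impose.

\begin{definition}\label{def:class}
An open set $F\subset\T$ is \emph{tame} if its boundary consists of finitely many disjoint, simple, closed, piecewise smooth curves, each having $F$ on exactly one side. A tame set $F'$ is an \emph{$r$-modification} of $F$ in either of two cases:
\begin{enumerate}
\item[(a)] $F'=\Phi(F)$ for a diffeomorphism with $\norm{\Phi-{\rm id}}_{C^1}\le r$;
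\item[(b)] $F'=F$ outside a closed disc $B$ of radius at most $r$, and any two points of $\partial B$ that are joined by a path in $F\cap B$ are joined by a path in $F'\cap B$.
\end{enumerate}
A class $\A$ of tame sets is \emph{$\delta$-admissible for $\Omega_0$} if it has the following two properties.
\begin{enumerate}
\item[(A1)] There are $F_j\in\A$ with $F_j\to\Omega_0$ and $P(F_j)\to P(\Omega_0)$.
\item[(A2)] There is $r>0$ such that $\A$ contains all $r$-modifications of every $F\in\A$ with
\begin{equation}\label{eq:near}
|F\triangle\Omega_0|<\delta,\qquad P(F)<P(\Omega_0)+\delta .
\end{equation}
\end{enumerate}
A pair $(\Omega,\gamma)$ is an \emph{$\A$-limit} if there are $F_j\in\A$ with $F_j\to\Omega$ whose boundary curves, apart from some of total length tending to zero, converge to the curves of $\gamma$ uniformly and in length.
\end{definition}

In the last situation the tangent vectors converge in $L^2$. By a diagonal argument, being an $\A$-limit is preserved under the convergence in Lemma~\ref{l:comp}.

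\begin{proposition}[Constrained flows]\label{p:flow}
Let $\Omega_0$ have finite perimeter and $0<|\Omega_0|<1$, and let $\A$ be $\delta$-admissible for $\Omega_0$. There are $T>0$ and a weak solution on $[0,T)$ starting from $\Omega_0$ such that $(\Omega(t),\gamma(t))$ is an $\A$-limit for almost every $t$. If $\delta>1$, one can take $T=\infty$.
\end{proposition}

The next two propositions treat states without hidden boundary.

\begin{proposition}[Contact]\label{p:contact}
Let $(\Omega_0,\gamma,g)$ be a state with $L(\gamma)=P(\Omega_0)$, and suppose that $\theta\ge2$ at some point. Then there is a weak solution on some interval $[0,T)$ starting from $\Omega_0$ with $\operatorname*{ess\,lim}_{t\downarrow0}D(t)=\infty$.
\end{proposition}

\begin{proposition}[No contact]\label{p:class}
Let $(\Omega_0,\gamma,g)$ be a state with $\theta\le1$ everywhere. Then there is a weak solution on some interval $[0,T)$ starting from $\Omega_0$ for which all times in $(0,T)$ are regular.
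\end{proposition}

The last proposition makes the argument of Subsection~\ref{ss:opt} rigorous. We call a closed curve \emph{horizontal} if, up to orientation, it is homotopic to $\{z=0\}$.

\begin{proposition}[Thin strips]\label{p:strip}
Let $\Omega_0$ be as in Theorem~\ref{thm:strip}, with $\lambda$ sufficiently small.
\begin{enumerate}
\item[(a)] Consider a weak solution on $[0,1)$ starting from $\Omega_0$ such that $\gamma(t)$ contains two horizontal curves for almost every $t$. Then $P(\Omega(t))<2$ on a set of times of positive measure.
\item[(b)] If $h_\pm=\pm\lambda u_0$ and $T_*<1$, then the second assertion of Theorem~\ref{thm:strip}(i) holds.
\end{enumerate}
\end{proposition}

Weak solutions can be \emph{concatenated}. Indeed, take one on $[0,T)$ with $T<\infty$. By (1) and (3), $\Omega(t)$ has a limit $\Omega(T)$ of the same area as $t\uparrow T$, and $P(\Omega(T))\le\lim_{t\uparrow T}\E(t)$. By Lemma~\ref{l:comp}, $f\in L^2(0,T;H^1)$. Hence attaching any weak solution that starts from $\Omega(T)$ gives a weak solution.

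\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $K:=P(\Omega_0)/\eps$. Call a weak solution on $[0,T)$ \emph{good} if $D\ge K$ almost everywhere on its singular set and $\E\le P(\Omega)+\eps$ on $[0,T)$.

\textbf{Step 1: Every set $\Omega_1$ of finite perimeter with $0<|\Omega_1|<1$ starts a good solution.}
The class of all tame sets is admissible, by the standard approximation of sets of finite perimeter. So Proposition~\ref{p:flow} gives a weak solution starting from $\Omega_1$. If $\operatorname*{ess\,lim}_{t\downarrow0}D=\infty$, we keep it.

Otherwise there are times $t_j\downarrow0$ at which (2) holds and $D(t_j)$ is bounded. Lemma~\ref{l:comp} yields a state $(\Omega_1,\gamma,g)$ with $L(\gamma)=\lim\E(t_j)\le P(\Omega_1)$, and therefore $L(\gamma)=P(\Omega_1)$. We then use instead the solution from Proposition~\ref{p:contact} or Proposition~\ref{p:class}, whichever applies.

In every case, on a short enough interval, either $D\ge K$ almost everywhere or all positive times are regular. After shortening the interval again, lower semicontinuity gives $P(\Omega(t))\ge P(\Omega_1)-\eps\ge\E(t)-\eps$.

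\textbf{Step 2: Exhaustion.}
Order the good solutions starting from $\Omega_0$ by extension. The union of a chain is a good solution, so Zorn's lemma provides a maximal one, defined on some $[0,T)$. If $T$ were finite, we could attach a good solution starting from $\Omega(T)$ and obtain a longer good solution. Hence $T=\infty$, and $K|\Sigma|\le\int_0^\infty D\,dt\le P(\Omega_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strip}]
We have $P(\Omega_0)\le2+C\lambda^2$ and $|\Omega_0|\ls\lambda$.

(i) A classical solution on $[0,1)$ would be bounded by two disjoint horizontal curves and would have $P\ge2$. This contradicts Proposition~\ref{p:strip}(a). The rest of (i) is Proposition~\ref{p:strip}(b).

(ii) Let $\A$ be the class of tame sets that contain a horizontal loop. It contains $\Omega_0$ and is closed under $r$-modifications for small $r$. So Proposition~\ref{p:flow} gives a global weak solution.

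Consider $F\in\A$ with $P(F)\le2.1$ and $|F|<1/2$. Suppose that all its boundary curves are contractible. They then enclose discs of total area at most $P(F)^2/4\pi<1/2$. The region outside these discs is connected and contains the loop, so it lies in $F$, which is impossible. Thus some boundary curve is not contractible. Since the boundary is null-homologous, there are at least two such curves. They are simple and disjoint from the loop, hence horizontal.

Consequently $\gamma(t)$ contains two horizontal curves for almost every $t$, and $\E\ge2$. By Proposition~\ref{p:strip}(a), we have $P(\Omega(t))<2\le\E(t)$ on a set $I\subset(0,1)$ of positive measure.

Now let $t_j\to\infty$. Since $D$ is integrable, there are times $t_j'\in(t_j,t_j+1)$ at which (2) holds and $D(t_j')\to0$, and $|\Omega(t_j)\triangle\Omega(t_j')|\to0$. Along a subsequence the states converge to a state with constant potential $c$ and with two horizontal curves. By Lemma~\ref{l:graphs} below, its curve system consists of two graphs. The curvature of a periodic graph has integral zero, so \eqref{eq:GT} gives $c\,\Ha(\{\theta=1\})=0$. Hence $c=0$ and both graphs are straight.

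(iii) For $t_1\in I$, follow the solution of (ii) on $[0,t_1)$ and attach a solution from Theorem~\ref{thm:main} starting from $\Omega(t_1)$. The energy is at least $2$ before $t_1$ and less than $2$ from $t_1$ on. So different times $t_1$ give different solutions. Two noncontractible curves have total length at least $2$, so after $t_1$ all curves are contractible. Finally, flat horizontal strips have perimeter $2$. By lower semicontinuity they are at a positive distance from the sets of perimeter at most $\E(1)$.
\end{proof}

\section{Flows with a topological constraint}\label{S:flow}

This section proves Proposition~\ref{p:flow}. We use minimizing movements as in \cite{LS}, but with a power of the distance close to one and a time step that is chosen afterwards. Changing the power amounts to a change of time (compare \cite{AGS}), and it will give us the sharp constant in (3).

For a large integer $n$ let $\alpha:=1+1/n$ and $\kappa:=n^{-2n}$, and define
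\[
Gu:=(-\Delta)^{-1}(u-\bar u)+n\bar u,\qquad\norm u_*^2:=\int_\T u\,Gu,\qquad\phi(y):=n\big((y+\kappa^2)^{\alpha/2}-\kappa^\alpha\big).
\]
Given $\Omega_{k-1}$, with characteristic function $\chi_{k-1}$, we consider
\[
J(F):=P(F)+\phi\big(\norm{\mathbf 1_F-\chi_{k-1}}_*^2\big),\qquad F\in\A .
\]
The function $\phi$ is Lipschitz on $[0,\infty)$, and $G$ maps $L^\infty$ to $C^1$ and $L^2$ to $L^\infty$. In particular, the second term of $J$ is Lipschitz with respect to $L^1$, with a constant $\Lambda=\Lambda(n)$.

\subsection{One time step}

\begin{lemma}\label{l:step}
Let $F_j$ be a minimizing sequence for $J$ that satisfies \eqref{eq:near}. A subsequence converges to an $\A$-limit $(\Omega_k,\gamma_k)$, with $P(F_j)\to L(\gamma_k)$. If we set
\[
d_k:=\norm{\chi_k-\chi_{k-1}}_*,\qquad\tau_k:=\frac1{2\phi'(d_k^2)},\qquad f_k:=-\frac{G(\chi_k-\chi_{k-1})}{\tau_k},
\]
then $(\Omega_k,\gamma_k,f_k)$ is a state.
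\end{lemma}

\begin{proof}
Constants in this proof may depend on $n$ and $k$. Let $\eps_j:=J(F_j)-\inf J$. By (A2), every $r$-modification $F'$ of $F_j$ satisfies
\begin{equation}\label{eq:almost}
P(F_j)\le P(F')+\Lambda|F_j\triangle F'|+\eps_j .
\end{equation}

\textbf{Step 1: Replacing arcs by chords.}
Let $B$ be a closed disc of small radius $\rho$ whose boundary meets $\partial F_j$ transversally. For a given center this is true for almost every $\rho$. The set $\partial F_j\cap B$ consists of finitely many arcs and closed curves. Let $\ell_i$ be their lengths. Let $e_i$ be their \emph{excesses}, that is, the length minus the distance between the endpoints, with $e_i=\ell_i$ for a closed curve.

Delete the closed curves and replace each arc by its chord. Disjoint arcs have non-interlacing endpoints, so the chords are disjoint. We obtain a tame set $F'$ that agrees with $F_j$ outside $B$. Two points of $\partial B$ that are separated by no arc are separated by no chord, so $F'$ is an $r$-modification.

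Almost every point of $F_j\triangle F'$ has odd winding number with respect to one of the deleted curves, or to one of the loops formed by an arc and its chord. The $i$-th of these lies in an ellipse with axes of length $\ell_i$ and at most $(2\ell_ie_i)^{1/2}$. Hence
\[
|F_j\triangle F'|\le\min\Big\{\pi\rho^2,\ 2\sum\ell_i^{3/2}e_i^{1/2}\Big\}.
\]
The first bound and \eqref{eq:almost} give
\begin{equation}\label{eq:e1}
\sum e_i\le\pi\Lambda\rho^2+\eps_j .
\end{equation}
So $\ell_i\le3\rho$ if $\rho$ is small and $j\ge j(\rho)$. The second bound and Young's inequality then give
\begin{equation}\label{eq:e2}
\sum e_i\le36\Lambda^2\rho^2\,\Ha(\partial F_j\cap B)+2\eps_j .
\end{equation}

\textbf{Step 2: The limit curves.}
By \eqref{eq:e1}, a short boundary curve of length $\ell$ satisfies $\ell\le C\ell^2+\eps_j$. So each curve has length either at most $2\eps_j$ or at least some $c>0$. Cover $\T$ by discs of radius about $\rho$, with bounded overlap, such that the discs of half the radius still cover. By \eqref{eq:e2}, the curves of the first kind have total length at most $C\rho^2+C\rho^{-2}\eps_j$. Since $\rho$ is arbitrary, this total length tends to zero.

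The remaining curves are bounded in number. Along a subsequence they converge uniformly to a family $\gamma_k$, their lengths converge, and $F_j\to\Omega_k$. We parametrize $\gamma_k$ by the limit of arclength. The excess of a subarc is at most that of the whole arc, so \eqref{eq:e1} yields, for nearby $s$ and $s'$,
\[
|s-s'|-|\gamma_k(s)-\gamma_k(s')|\le C|s-s'|^2 .
\]
Thus $\gamma_k$ has unit speed, $P(F_j)\to L(\gamma_k)$, and \eqref{eq:bounds} holds.

On a parameter interval of length $\ell$ with excess $e$, the mean square deviation of $\gamma_k'$ from its average is $1-(1-e/\ell)^2\le2e/\ell$. By Campanato's criterion $\gamma_k\in C^{1,1/2}$. Therefore the length of $\gamma_k$ in a disc of radius $\rho$ is at most $C\rho$. Now \eqref{eq:e2} improves the bound on the excess to $e\le C\ell^3$, and the same criterion gives $\gamma_k\in C^{1,1}$.

\textbf{Step 3: The multiplicity is at most two almost everywhere.}
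At almost every point of $\gamma_k$ all branches are tangent. Suppose that three branches are tangent at some point. Let $U$ be the open rectangle centered there with sides $2\rho$, parallel to the tangent, and $\rho/2$. For small $\rho$ we have $\liminf\Ha(\partial F_j\cap U)\ge6\rho$, while $P(U)=5\rho$. For almost every small $\rho$ the sets $F_j\cup U$ are $r$-modifications. Then \eqref{eq:almost} gives $\rho\le\Lambda\rho^2$, which is false for small $\rho$.

\textbf{Step 4: The Gibbs--Thomson law.}
Let $\Phi_\sigma$ be the flow of a smooth field $\xi$. For small $|\sigma|$ we have $\Phi_\sigma(F_j)\in\A$. Letting $j\to\infty$, we see that
\[
\sigma\mapsto L(\Phi_\sigma\circ\gamma_k)+\phi\big(\norm{\chi_k+v_\sigma-\chi_{k-1}}_*^2\big),\qquad v_\sigma:=\mathbf 1_{\Phi_\sigma(\Omega_k)}-\chi_k,
\]
is minimal at $\sigma=0$. Since $\norm{v_\sigma}_*^2\le C\norm{v_\sigma}_1\norm{v_\sigma}_2=o(\sigma)$, differentiation gives \eqref{eq:var} for $(\Omega_k,\gamma_k,f_k)$. By \eqref{eq:point} in the appendix, $H=f_k$ where $\theta=1$ and $H=0$ where $\theta=2$. Together with Step 3, this is \eqref{eq:GT}.
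\end{proof}

\subsection{Proof of Proposition~\ref{p:flow}}

\textbf{Step 1: Discrete estimates.}
Let $L_0:=P(\Omega_0)$, $L_k:=L(\gamma_k)$, and $t_k:=\tau_1+\dots+\tau_k$. We test $J$ with the sequence in (A1) if $k=1$, and with the previous minimizing sequence if $k>1$. This gives $\inf J\le L_{k-1}$.

Hence a minimizing sequence eventually satisfies $P(F_j)<L_0+\delta$, and its distance to $\Omega_{k-1}$ in the norm $\norm\cdot_*$ tends to zero as $n\to\infty$, uniformly in $k$. As long as Lemma~\ref{l:step} applies, we have $L_k+\phi(d_k^2)\le L_{k-1}$ and, for large $n$,
\[
\frac{\kappa^{2-\alpha}}{n\alpha}\le\tau_k=\frac{(d_k^2+\kappa^2)^{1-\alpha/2}}{n\alpha}\le\frac1n .
\]
The lower bound and $\kappa^{2\alpha-2}=n^{-4}$ give $n\alpha\kappa^\alpha\le4n^{-2}\tau_k$. Therefore
\begin{equation}\label{eq:disc}
\tau_k\norm{\nabla f_k}_2^2\le\frac{d_k^2}{\tau_k}\le\alpha\phi(d_k^2)+n\alpha\kappa^\alpha\le\alpha(L_{k-1}-L_k)+\frac{4\tau_k}{n^2}.
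\end{equation}
By the Cauchy--Schwarz inequality, for $l>k$,
\begin{equation}\label{eq:hold}
\norm{\chi_l-\chi_k}_*^2\le(t_l-t_k)(2L_0+4t_l).
\end{equation}
So there is $T>0$ such that, for large $n$, the minimizing sequences satisfy \eqref{eq:near} as long as $t_{k-1}\le T$. The scheme can thus be continued up to time $T$. If $\delta>1$, every $T$ works, and we add a diagonal argument below.

\textbf{Step 2: Conditions (1) and (3).}
Define $\Omega^n,\gamma^n,f^n,\E^n$ to be $\Omega_k,\gamma_k,f_k,L_k$ on $(t_{k-1},t_k]$, and let $D^n:=\norm{\nabla f^n}_2^2$. By \eqref{eq:hold}, the area of $\Omega^n(t)$ differs from $|\Omega_0|$ by $O(n^{-1/2})$. By \eqref{eq:disc}, \eqref{eq:hold}, Lemma~\ref{l:comp}, and Helly's theorem, we may pass to a subsequence along which
\[
\Omega^n(t)\to\Omega(t)\text{ uniformly in }t,\qquad f^n\rightharpoonup f\text{ in }L^2(0,T;H^1),\qquad\E^n\to\E\text{ pointwise}.
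\]
The family $\Omega(t)$ is $L^1$-continuous. Since $\tau_k\Delta f_k=\chi_k-\chi_{k-1}-(\bar\chi_k-\bar\chi_{k-1})$, we obtain (1). Since $\alpha\to1$, estimate \eqref{eq:disc} gives (3).

\textbf{Step 3: Condition (2).}
We follow R\"oger's use of the locality of curvature \cite{Roe}. Fix $\xi\in C^1(\T;\R^2)$ and let
\[
a_n(t):=\int_{\Omega^n(t)}\Div(f^n\xi),\qquad a(t):=\int_{\Omega(t)}\Div(f\xi).
\]
Then $a_n\rightharpoonup a$ in $L^2(0,T)$.

Suppose that $D^n(t)$ is bounded along a subsequence. By Lemma~\ref{l:comp}, a further subsequence converges to a state $(\Omega(t),\gamma,g)$, and $a_n(t)\to\int_{\partial^*\Omega(t)}g\,\xi\cdot\nu\,d\Ha$. By \eqref{eq:GT}, $-g\nu$ is the curvature vector of $\gamma$ on $\partial^*\Omega(t)$. By locality (see the appendix), it is the same for all curve systems that bound $\Omega(t)$. So the limit of $a_n(t)$ does not depend on the subsequence. For every $M$ and $t$ it follows that
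\[
(a_n(t)-a_{n'}(t))\,\mathbf 1_{\{D^n(t)\le M,\ D^{n'}(t)\le M\}}\to0\qquad\text{as }n,n'\to\infty .
\]
Since $|\{D^n>M\}|\le C/M$, the sequence $a_n$ is Cauchy in measure. Its limit must be $a$.

We pass to a subsequence along which $a_n\to a$ almost everywhere, for all $\xi$ in a countable dense set. By Fatou's lemma, $\liminf D^n(t)<\infty$ for almost every $t$. For almost every $t$ we thus obtain a state $(\Omega(t),\gamma(t),g)$ with $L(\gamma(t))=\E(t)$ and $g=f(t)$ on $\partial^*\Omega(t)$, and $(\Omega(t),\gamma(t))$ is an $\A$-limit. Condition \eqref{eq:GT} involves the potential only on $\partial^*\Omega(t)$, so we may replace $g$ by $f(t)$. \qed

\section{Opening a point of contact}\label{S:contact}

We now prove Proposition~\ref{p:contact}. We use the intersection number of two paths, each of which avoids the endpoints of the other. It is invariant under homotopies that preserve this condition.

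\subsection{The constraint}

Let $N\ge2$ branches of $\gamma$ pass through a point. They do not cross, so they are tangent there. In suitable coordinates centered at this point, and in a small square $Q=(-\rho,\rho)^2$, the system $\gamma$ consists of $N$ graphs
\[
h_1\le\dots\le h_N,\qquad h_i(0)=0,\qquad|h_i'|\le\tfrac12 .
\]
They can be ordered because they are uniform limits of disjoint arcs. Since $L(\gamma)=P(\Omega_0)$, we have $h_i<h_{i+1}$ almost everywhere. By \eqref{eq:bounds}, the regions cut out by the graphs belong alternately to $\Omega_0$ and to its complement. We identify $\Omega_0$ with a union of components of $\T\setminus\gamma$. The problem is invariant under $(\Omega,f)\mapsto(\T\setminus\Omega,-f)$, so we may assume that the region above $h_N$ lies in $\Omega_0$.

Choose two points $a,b$ in the film $\{h_{N-1}<z<h_N\}$ with abscissae $x_a<0<x_b$. Let $\omega$ be the path that goes vertically from $a$ to the graph of $h_N$, follows this graph, and descends vertically to $b$.

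We also choose a path $\beta$ across the film. It starts at $p:=(0,\rho/2)$ and descends to the origin. If $N=2$, it continues vertically to $q:=-p$. If $N\ge3$, it follows the graph of $(h_{N-2}+h_{N-1})/2$ to a point $q\in\{h_{N-2}<z<h_{N-1}\}$ with abscissa in $(0,x_b)$. In both cases $\beta$ has intersection number $\pm1$ with $\omega$, and $\beta\setminus\Omega_0$ is a compact $\Ha$-null set.

Let $B_p,B_q,B_a,B_b$ be discs of a small radius $\rho_1$ around the four points. We require that the closed doubled discs are disjoint from each other and from $\gamma$, and that those around $p$ and $q$ are disjoint from $\omega$. Define
\[
\A:=\left\{F\text{ tame}:\ \begin{array}{l}F\text{ contains a path from $B_p$ to $B_q$ that avoids $a$ and $b$}\\ \text{and has nonzero intersection number with }\omega\end{array}\right\}.
\]

\begin{lemma}\label{l:adm}
The class $\A$ is $\delta$-admissible for $\Omega_0$ if $\delta$ is small.
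\end{lemma}

\begin{proof}
For (A1), cover $\beta\setminus\Omega_0$ by finitely many open discs whose radii have a small sum. The rest of $\beta$ is a compact subset of $\Omega_0$. So it lies in the superlevel sets of all sufficiently fine mollifications of $\mathbf 1_{\Omega_0}$. Suitable superlevel sets are smooth and approximate $\Omega_0$ in $L^1$ and in perimeter. Their union with the discs, taken in general position, is tame and contains $\beta$.

For (A2), let $F\in\A$ satisfy \eqref{eq:near}. By lower semicontinuity of the perimeter, the length of $\partial F$ in the four doubled discs is as small as we wish if $\delta$ is small. So most circles between $B_a$ and $2B_a$ miss $\partial F$. Since $|F\cap2B_a|$ is small, one of them lies outside $F$. The same holds at $b$. Hence
\begin{equation}\label{eq:avoid}
\text{no path in $F$ that starts in $B_p$ can reach $B_a\cup B_b$.}
\end{equation}

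Similarly, there is a circle between $B_p$ and $2B_p$, together with a chord of it that meets $\frac12B_p$, such that both miss $\partial F$. The path in the definition of $\A$ meets this circle, so circle and chord lie in $F$. We can therefore change the path inside $2B_p$ so that it starts in $\frac12B_p$. In the same way we let it end in $\frac12B_q$. Its intersection number with $\omega$ does not change.

An $r$-modification of $F$ contains a path that is uniformly within $2r$ of this one. In case (b) of Definition~\ref{def:class} we obtain it by replacing the pieces inside $B$, and by dropping an initial or final piece inside $B$. If $r\le\rho_1/8$, the new path still joins $B_p$ to $B_q$. By \eqref{eq:avoid} it has the same intersection number.
\end{proof}

\begin{lemma}\label{l:block}
There is no state $(\Omega_0,\tilde\gamma,\tilde g)$ with $L(\tilde\gamma)=P(\Omega_0)$ such that $(\Omega_0,\tilde\gamma)$ is an $\A$-limit.
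\end{lemma}

\begin{proof}
Suppose there is one, with approximating sets $F_j\in\A$. Both $\gamma$ and $\tilde\gamma$ have image $\overline{\partial^*\Omega_0}$. In $Q$, the slope of $\tilde\gamma$ is therefore at most $1/2$ almost everywhere, and by continuity everywhere. Thus in $Q$ the system $\tilde\gamma$ also consists of ordered graphs over $(-\rho,\rho)$ that are distinct almost everywhere. These must be $h_1,\dots,h_N$.

Fix a compact interval $I\subset(-\rho,\rho)$ that contains $[x_a,x_b]$ in its interior. There are $N$ disjoint subarcs of $\partial F_j$ that converge uniformly to the $N$ graphs over a neighborhood of $I$. Let $n_j(x)$ be the number of points of $\partial F_j$ on $\{x\}\times[-\frac34\rho,\frac34\rho]$. For large $j$ we have $n_j\ge N$ on $I$. By the area formula and the convergence of the tangents, $\int_In_j\,dx\to N|I|$. So there are abscissae $x_a^j\to x_a$ and $x_b^j\to x_b$ at which $n_j=N$.

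At these abscissae, the only points of $\partial F_j$ are one on each of the $N$ subarcs. Hence the vertical segments that lead from the top subarc down into $B_a$ and $B_b$ meet $\partial F_j$ only at their upper ends. By \eqref{eq:avoid}, a path in $F_j$ that starts in $B_p$ cannot meet these segments. It cannot meet the top subarc either, since $F_j$ is open.

The two segments, the part of the top subarc between them, and short connections inside $B_a$ and $B_b$ form a path $\omega_j$ from $a$ to $b$. These paths converge uniformly to $\omega$. Every path in $F_j$ from $B_p$ to $B_q$ is disjoint from $\omega_j$. For large $j$ it therefore has intersection number zero with $\omega$. This contradicts $F_j\in\A$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:contact}}

By Lemma~\ref{l:adm} we can apply Proposition~\ref{p:flow} to $\A$. Suppose that $D$ does not tend essentially to infinity as $t\downarrow0$. Then there are times $t_j\downarrow0$ at which $D$ is bounded, (2) holds, and $(\Omega(t_j),\gamma(t_j))$ is an $\A$-limit. Lemma~\ref{l:comp} yields a state $(\Omega_0,\tilde\gamma,\tilde g)$ for which $(\Omega_0,\tilde\gamma)$ is an $\A$-limit and $P(\Omega_0)\le L(\tilde\gamma)=\lim\E(t_j)\le P(\Omega_0)$. This contradicts Lemma~\ref{l:block}. \qed

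\section{Entering the classical setting}\label{S:class}

In this section we prove Proposition~\ref{p:class}. We use the local theory in the following form; see \cite{ES,CHY}, and \cite{AFJM} for the periodic setting.

\begin{quote}
\textbf{(LE)} Every smooth set with embedded boundary starts a unique maximal classical solution. It is smooth for $t>0$ and attains its initial value in $C^{2,3/4}$. The time of existence is bounded below on a $C^3$-neighborhood of each such set.
\end{quote}

Our data have curvature only in $H^{1/2}$, so we need a priori estimates. Let $\Nb$ be a small $C^1$-neighborhood of a family of disjoint, simple, closed $C^1$ curves. The interfaces in $\Nb$ are uniformly Lipschitz and uniformly chord-arc, and their components are uniformly separated. In particular, the trace and extension operators between $H^1(\T)$ and $H^{1/2}(\Gamma)$ are uniformly bounded. Constants in this section may depend on $\Nb$, and norms are taken on $\Gamma$.

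The first estimate is a version of the differential inequality for the dissipation in \cite{COW,OSW}.

\begin{lemma}\label{l:D}
A classical solution with $\Gamma(t)\in\Nb$ satisfies
\begin{equation}\label{eq:D}
\frac{dD}{dt}+\norm V_{H^1}^2\le CD(1+D)^3 .
\end{equation}
The same holds, with a universal constant, for solutions of the form $\{|z|<h(x,t)\}$ with $0<h<1/4$ and $|h_x|\le1$. For these, $\norm H_2^2\ls D\ls\norm H_{H^{1/2}}^2$.
\end{lemma}

\begin{proof}
The integral of $H$ over each component is $0$ or $\pm2\pi$, so the trace and Poincar\'e inequalities give $\norm H_2^2\ls1+D$. Testing $\Delta f=0$ in each phase with extensions of functions in $H^{1/2}(\Gamma)$ gives
\begin{equation}\label{eq:flux}
\norm{\partial_\nu f^{\rm in}}_{H^{-1/2}}+\norm{\partial_\nu f^{\rm out}}_{H^{-1/2}}+\norm V_{H^{-1/2}}\ls D^{1/2}.
\end{equation}

For a symmetric strip, $f$ is even in $z$. A function on the upper boundary has an even extension $\Psi(x,|z|-h(x))$, where $\Psi$ is an extension from the line $\{z=0\}$. Its $H^1$ norm is controlled independently of $\min h$. So \eqref{eq:flux} holds with a universal constant, and the Dirichlet principle gives $D\ls\norm H_{H^{1/2}}^2$. Since $\int H\,ds=0$, we also have $\norm H_2^2\ls D$.

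Along the normal motion, $\dot H=-V_{ss}-H^2V$, and on either side of $\Gamma$ we have $\partial_tf=\dot H-V\partial_\nu f$. Differentiating the Dirichlet integral in each phase, we obtain
\[
\frac{dD}{dt}+2\int_\Gamma V_s^2=2\int_\Gamma H^2V^2+\int_\Gamma V^2\,(\partial_\nu f^{\rm in}+\partial_\nu f^{\rm out}).
\]
We have $\norm{V^2}_{H^{1/2}}\ls\norm V_\infty\norm V_{H^{1/2}}$ and, by interpolation and \eqref{eq:flux},
\begin{equation}\label{eq:Vinf}
\norm V_\infty+\norm V_{H^{1/2}}\ls\norm V_{H^{-1/2}}^{1/3}\norm V_{H^1}^{2/3}\ls D^{1/6}\norm V_{H^1}^{2/3}.
\end{equation}
So both the right-hand side of the identity and $\norm V_2^2$ are bounded by $C(1+D)D^{1/3}\norm V_{H^1}^{4/3}$. Young's inequality gives \eqref{eq:D}.
\end{proof}

\begin{lemma}\label{l:smooth}
Consider a classical solution on $(0,T)$, where $T\le1$, with $\Gamma(t)\in\Nb$ and $D\le M$. For suitable constant-speed parametrizations,
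\[
\norm{\gamma(t)-\gamma(t')}_{C^1}\le C(M)|t-t'|^{1/6},\qquad\norm{H(t)}_{H^m}\le C(M,m,t_1)\quad\text{for }t\ge t_1>0,\ m\in\mathbb N .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:D}, $\int_0^T\norm V_{H^1}^2\,dt\le C$. A constant-speed parametrization can be chosen with tangential velocity at most $2\int|HV|\,ds$. Hence $\norm{\gamma(t)-\gamma(t')}_\infty\ls|t-t'|^{1/2}$. Interpolation with the $H^2$ bound gives the first estimate.

Up to a constant, $f$ is the single layer potential of $V$. Consider a component of length $\ell$. From the kernel of the potential we subtract $\frac1{2\pi}\log|\sin(\pi(s-s')/\ell)|$, which represents $-\frac12|\partial_s|^{-1}$ modulo constants. Near the diagonal the remaining kernel $K(s,s')$ equals
\[
\frac1{2\pi}\log\Big|\int_0^1\gamma'(s'+\sigma(s-s'))\,d\sigma\Big|
\]
plus a smooth function of $s-s'$ and $\gamma(s)-\gamma(s')$. Away from the diagonal, and between different components, $K$ is a smooth function of the parameters and the points. The Moser estimates for compositions give
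\[
\sup_{s'}\norm{K(\cdot,s')}_{H^{m+1}}\ls1+\norm{\gamma'}_{H^{m+1}}\ls1+\norm H_{H^m}.
\]
Applying $|\partial_s|$ to the boundary condition $f=H$, we conclude that
\begin{equation}\label{eq:R}
V=-2|\partial_s|H+R,\qquad\norm R_{H^m}\le C_m\norm V_\infty(1+\norm H_{H^m})\quad(m\ge0).
\end{equation}

Let $A:=1+\norm H_\infty+\norm V_\infty$ and $Y_m:=1+\norm H_{H^m}^2$. By \eqref{eq:R} with $m=0$, we have $\norm H_\infty\ls1+\norm V_\infty$. So \eqref{eq:Vinf} gives $\int_0^TA^3\,dt\le C$.

Along the normal motion, $\partial_t\partial_s=\partial_s\partial_t-HV\partial_s$ and $\partial_t\,ds=HV\,ds$. Using \eqref{eq:R} in $\dot H=-V_{ss}-H^2V$, we get
\[
\frac d{dt}\norm{\partial_s^mH}_2^2+4\norm{|\partial_s|^{m+3/2}H}_2^2=2\int\partial_s^{m+1}H\,\partial_s^{m+1}R+\sum_{i+j+l=m}c_{ijl}\int\partial_s^mH\,\partial_s^iH\,\partial_s^jH\,\partial_s^lV .
\]
The first term on the right is at most $CAY_{m+1}$. By the product estimate and \eqref{eq:R}, the sum is at most
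\[
CA^2Y_m^{1/2}\big(Y_m^{1/2}+\norm V_{H^m}\big)\le C(AY_{m+1}+A^3Y_m).
\]
Since $Y_{m+1}\ls Y_m^{1/3}Y_{m+3/2}^{2/3}$, Young's inequality yields
\[
\frac{dY_m}{dt}+cY_{m+3/2}\le C_mA^3Y_m .
\]
By Gronwall's lemma, a bound on $Y_m$ at one time gives bounds on $Y_m$ and on $\int Y_{m+1}\,dt$ afterwards. The latter gives a bound on $Y_{m+1}$ at some slightly later time. As $Y_0$ is bounded, the second estimate follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:class}]
The curves of $\gamma$ are disjoint and simple, and $H=g\in H^{1/2}$. So $\gamma\in H^{5/2}$. Let $\Nb$ be a neighborhood of $\gamma$ as above. Mollification gives smooth embedded curves that converge to $\gamma$ in $H^{5/2}$. Their dissipations are bounded, by the Dirichlet principle.

Consider the classical solutions starting from these curves. By Lemmas~\ref{l:D} and~\ref{l:smooth}, there is a uniform $T>0$ up to which, as long as they exist, they stay well inside $\Nb$ and have bounded dissipation. By Lemma~\ref{l:smooth} and (LE), they cannot cease to exist before $T$.

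A subsequence converges, smoothly for $t>0$ and in $C^1$ uniformly up to $t=0$, to a classical solution on $(0,T)$ with initial boundary $\gamma$. With $\E:=P(\Omega)$, it is a weak solution.
\end{proof}

\section{Collapse of thin strips}\label{S:strip}

It remains to prove Proposition~\ref{p:strip}. Constants in this section do not depend on $\lambda$, which is small. The states that occur satisfy
\begin{equation}\label{eq:thin}
\gamma\text{ contains two horizontal curves},\qquad L(\gamma)\le2+C\lambda^2,\qquad\lambda\ls|\Omega|\ls\lambda .
\end{equation}

\begin{lemma}\label{l:graphs}
Let a state satisfy \eqref{eq:thin} and $D\le\lambda^{3/2}$. Then $\norm f_{H^1}\ls\lambda^{1/4}$. The system $\gamma$ consists of two graphs $g_-\le g_+$ with $|g_\pm'|\le1$ and $\norm{g_\pm'}_2\ls\lambda$, and $\Omega=\{g_-<z<g_+\}$. Both graphs lie within $C\lambda$ of some height $m$.
\end{lemma}

\begin{proof}
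Write $\gamma'=(\gamma_x',\gamma_z')$. Since $\int|\gamma_x'|\,ds\ge2$, we have
\begin{equation}\label{eq:tilt}
\int_\gamma(\gamma_z')^2\,ds\le2(L(\gamma)-2)\ls\lambda^2 .
\end{equation}
A horizontal line that misses $\gamma$ lies in a single phase. So the compact set of heights met by $\gamma$ or $\overline\Omega$ has measure at most $\int|\gamma_z'|\,ds+|\Omega|\ls\lambda$. Choose a smooth periodic function $\eta(z)$ with $\eta'=1$ on this set and $|\eta|,|\eta'|\le1$. Testing \eqref{eq:var} with $\xi=(0,\eta)$ gives
\[
|\bar f|\,|\Omega|\ls\lambda^2+|\Omega|^{1/2}D^{1/2}.
\]
Hence $\norm f_{H^1}\ls\lambda^{1/4}$.

By \eqref{eq:arc} in the appendix, $\norm H_{L^2(\gamma)}\ls\lambda^{1/4}$. So the tangent of each curve is almost constant, and no curve is contractible. Since $L(\gamma)<3$, there are only the two horizontal curves, and they are graphs of small slope. The remaining assertions follow from \eqref{eq:tilt} and $|\Omega|\ls\lambda$.
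\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:strip}]
(a) Suppose that there are a sequence $\lambda\to0$ and corresponding solutions with $P(\Omega(t))\ge2$ for almost every $t\in(0,1)$. Then
\begin{equation}\label{eq:small}
\int_0^1D\,dt\ls\lambda^2,\qquad\E(t)-P(\Omega(t))\ls\lambda^2\quad\text{for a.e.\ }t .
\end{equation}
The set of times with $D>\lambda^{3/2}$ has measure $O(\lambda^{1/2})$. After passing to a subsequence, for almost every $t$ Lemma~\ref{l:graphs} applies for all small $\lambda$. Let $m_\lambda(t)$ be the height it provides.

\textbf{Step 1: The limit.}
By \eqref{eq:small}, the measures $\chi(t)/\lambda$ are bounded and weakly equicontinuous in $t$. Along a subsequence they converge, for every $t$, to measures $\varrho(t)\ge0$ of constant positive mass, and $(f-\bar f)/\lambda\rightharpoonup w$ in $L^2(0,1;H^1)$. We have
\[
\partial_t\varrho=\Delta w,\qquad\varrho(0)=2u_0\,dx\otimes\delta_{z=0}.
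\]
For almost every $t$, the measure $\varrho(t)$ is concentrated on the line $z=m(t):=\lim m_\lambda(t)$. By continuity it is concentrated on a single line for every $t$.

Let $t_1<t_2$, and let $d$ be the distance between $m(t_1)$ and $m(t_2)$. We test the equation with $\min\{\operatorname{dist}(z,m(t_1)),d\}$, whose Dirichlet integral is $2d$. This gives
\[
d\ls(t_2-t_1)\int_{t_1}^{t_2}\norm{\nabla w}_2^2\,dt .
\]
Summing over fine partitions shows that $m\equiv0$. Thus $\varrho(t)=2u(t)\otimes\delta_{z=0}$ with a measure $u(t)\ge0$.

\textbf{Step 2: The linearized law.}
Consider a time at which Lemma~\ref{l:graphs} applies. By \eqref{eq:GT},
\[
\mp\Big(\frac{g_\pm'}{\sqrt{1+(g_\pm')^2}}\Big)'=f(x,g_\pm)\,\mathbf 1_{\{g_-<g_+\}} .
\]
We multiply by a smooth function $\zeta(x)$ of mean zero, add the two equations, and make three replacements.
\begin{itemize}
\item Replacing the quotient by $g_\pm'$ costs $O(\lambda^2)$.
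\item By \eqref{eq:small}, the set $\{g_-=g_+\}$ has measure $O(\lambda^2)$. So dropping the indicator costs $O(\lambda\norm f_{H^1})=O(\lambda^{5/4})$.
\item Replacing $f(x,g_\pm)$ by $f(x,0)$ costs $O((\lambda+|m_\lambda|)^{1/2}D^{1/2})$.
\end{itemize}
The result is
\[
-\int_{\Omega(t)}\zeta''=2\int_0^1\zeta(x)\,f(x,0)\,dx+O\big(\lambda^{5/4}+|m_\lambda|^{1/2}D^{1/2}\big).
\]
After division by $\lambda$, the error tends to zero in $L^1(0,1)$, by \eqref{eq:small} and dominated convergence. The two main terms are then bounded in $L^2(0,1)$, so the times with $D>\lambda^{3/2}$ do not contribute in the limit. We obtain $\hat w(k,0)=k^2\hat u(k)$ for $k\ne0$, where the hat denotes Fourier coefficients in $x$.

On the other hand, $\partial_t\varrho=\Delta w$ reads $\hat w_{zz}-k^2\hat w=2\,\partial_t\hat u\,\delta_0$ on $\R/\mathbb Z$. This gives $\partial_t\hat u=-|k|\tanh(|k|/2)\,\hat w(k,0)$. So $u$ solves \eqref{eq:lin} with initial value $u_0$, and \eqref{eq:neg} contradicts $u\ge0$.

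(b) By uniqueness, the classical solution is even in $z$. As long as it has the form $\{|z|<h\}$ with $h<1/4$ and $|h_x|\le1$, Lemma~\ref{l:D} applies. It gives $D\ls\lambda^2$ initially, and hence at all these times, since $T_*<1$. It follows that $\norm h_{H^2}\ls\lambda$. So the solution keeps this form on all of $(0,T_*)$.

By \eqref{eq:D}, $\norm V_\infty$ is integrable in time. Hence $h(t)$ converges uniformly, and then in $C^1$, to some $h_*\ge0$ as $t\uparrow T_*$. If $\min h_*>0$, then Lemma~\ref{l:smooth} and (LE) would extend the solution beyond $T_*$. Therefore $\min h_*=0$.
\end{proof}

\appendix

\section{Elementary bounds}

\paragraph{Locality.}
Two unit-speed curves of class $H^2$ have the same tangent line and the same curvature vector at $\Ha$-almost every common point. Indeed, transversal intersections are isolated. Near a tangential intersection both curves are graphs, and the derivatives of two Sobolev functions agree almost everywhere on the set where the functions agree.

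Let $\gamma$ bound $\Omega$. By \eqref{eq:bounds}, the normals of the branches through almost every point add up to the outer normal $\nu_\Omega$ on $\partial^*\Omega$, and to zero elsewhere. So $\theta$ is odd exactly on $\partial^*\Omega$, and where $\theta\ge2$ two of the branches have opposite normals. Integration by parts shows that \eqref{eq:var} is equivalent to
\begin{equation}\label{eq:point}
\theta H\nu=f\,\nu_\Omega\,\mathbf 1_{\partial^*\Omega}\qquad\Ha\text{-a.e.\ on }\gamma .
\end{equation}
In particular, \eqref{eq:GT} implies \eqref{eq:var}.

\paragraph{Curvature.}
A state satisfies $|H|\le|f|$. Consider an arc of length $\ell\le1/4$ along which the tangent stays within the angle $\pi/4$ of a fixed direction. It is a Lipschitz graph, so the trace inequality gives
\begin{equation}\label{eq:arc}
\norm H_{L^2(\rm arc)}\le C\norm f_{H^1}
\end{equation}
with a universal constant. The tangent therefore turns by at most $C\ell^{1/2}\norm f_{H^1}$. By continuity, every arc of length at most $\ell_0:=\min\{1/4,\,c\norm f_{H^1}^{-2}\}$ is such a graph and satisfies \eqref{eq:arc}. In particular, every closed curve is longer than $\ell_0$.

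\begin{proof}[Proof of Lemma~\ref{l:comp}]
We bound the mean of $f$ as in \cite{Che96}. Let $\chi_r$ be the mollification of $\chi$ on scale $r$, and let $\xi:=\nabla\Delta^{-1}(\chi_r-|\Omega|)$. For $r=r(L_0,m_0)$ small, we have
\[
\int_\Omega\Div\xi\ge|\Omega|(1-|\Omega|)-CrL_0\ge c>0,\qquad\norm\xi_{C^1}\le C .
\]
Then \eqref{eq:var} gives $c|\bar f|\le C(1+\norm{\nabla f}_2)$.

Now let $\norm{\nabla f_j}_2$ be bounded. By \eqref{eq:arc}, the curves are bounded in number and in $H^2$, and their lengths are bounded below. A subsequence therefore converges as stated. The limit $\gamma$ is a curve system, and \eqref{eq:bounds} and \eqref{eq:var} pass to the limit.

It remains to verify \eqref{eq:GT}. The inequality $\norm{v\circ\gamma_j}_2^2\le C\norm v_2\norm v_{H^1}$ holds uniformly in $j$. Applying it to $f_j-f$, and approximating $f$ by smooth functions, we get $f_j\circ\gamma_j\to f\circ\gamma$ in $L^2$. Since $H_j=\mathbf 1_{\{\theta_j=1\}}f_j$, each branch of the limit satisfies $H=\psi f$ for some function $0\le\psi\le1$.

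Where $\theta\ge2$, two branches have opposite normals and hence opposite values of $H$. Both values are nonnegative multiples of $f$, so they vanish. By locality, $H=0$ on all branches there. Finally, \eqref{eq:point} gives $H=f$ where $\theta=1$, and $f=0=H$ where $\theta\ge3$ is odd.
\end{proof}

\end{document}
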